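\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Ground state energy of the Hubbard model]
{On the ground state energy of the weakly interacting Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the ground state energy per site of the Hubbard model on $\Z^d$ through fourth order in the coupling $U$, with an error $O(|U|^{4+1/20})$. The thermodynamic limit is taken first. The result holds in every dimension and at every filling, including nested and van Hove Fermi surfaces. The answer is the Brueckner--Goldstone series plus the anomalous term predicted by Kohn and Luttinger, which comes from a displacement of the Fermi surface of the true ground state. The proof is variational and uses no cluster expansion.
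\end{abstract}

\maketitle

\section{Introduction}

We consider the Hubbard model on $\Z^d$ at zero temperature, fixed density, and small coupling $U$ of either sign. We find its ground state energy per site through order $U^4$, with the thermodynamic limit taken before $U\to0$.

The obstacle is the Fermi surface. The free Hamiltonian has no gap and the interaction is extensive, so analytic perturbation theory does not apply. The formal expansion of Brueckner and Goldstone \cite{Go} is nevertheless in constant use; see \cite{MV} for the Hubbard model. Kohn and Luttinger \cite{KL} argued in 1960 that it is in general wrong, because it keeps the Fermi surface fixed while the interaction deforms it, and that \emph{anomalous} terms must be added; see also \cite{LW}. For an on-site interaction, the first such term should be of order $U^4$. The problem is to decide whether these predictions describe the actual ground state energy.

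Renormalization group methods control the deformation order by order \cite{FST}. Convergent expansions exist in one dimension \cite{BFM}, where there is also the exact solution \cite{LiWu}, and for Dirac points \cite{GM}. In two dimensions they exist for asymmetric Fermi curves \cite{FKT}, and down to exponentially small temperatures at low filling \cite{BGM} and at half filling \cite{AMR}. Where they apply, they also approximate the ground state energy. But they are long, they depend on the geometry of the Fermi surface, and the three-dimensional results we know of are partial \cite{DMR}.

We start instead from the method of Barbaroux, Chen, Vougalter and Vugalter \cite{BCVV} for a single electron coupled to massless photons. They split the \emph{true ground state} into an explicit perturbative part and a remainder, and measure the remainder in the semi-norm of the free Hamiltonian. The errors which this semi-norm misses are controlled by a bound on the photon number, which takes the place of a gap. In an extensive system the splitting has to be multiplicative, so we implement it by a unitary transformation in the manner of \cite{SW,GW}. The number bound comes from the Pauli principle. The further ingredient is an operator norm estimate for fermionic diagrams, Lemma \ref{lm:diag}, which needs no spatial decay of the propagators and hence no geometry.

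For $d\geq3$, and for $d=2$ at general filling, the best earlier estimate at fixed density known to us is that of Bach and Poelchau \cite{BP}. They show that Hartree--Fock theory is accurate to order $U^{4/3}$ up to logarithms, which does not reach the term of order $U^2$. The low density limit is treated in \cite{Gi,SY}. For continuum fermions, the leading correlation energy has been derived in the mean-field regime \cite{BNPSS,CHN} and in the dilute regime \cite{GHNS}, and an upper bound at high density in the thermodynamic limit appears in \cite{BLPS}. The anomalous term does not enter these results.

\section{Definition of the model}

Let $\Lambda=(\Z/L\Z)^d$ with $d\ge1$, let $M=L^d$, and let $\Lambda^*=\frac{2\pi}{L}\Lambda\subset\T^d$. The torus $\T^d$ carries the normalized Lebesgue measure $dp$. On the fermionic Fock space over $\fh=\ell^2(\Lambda)\otimes\mathbb{C}^2$, the Hamiltonian is
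\begin{equation}
H=\sum_{\sigma=\up,\dn}\sum_{p\in\Lambda^*}\eps_\sigma(p)\,c^*_{p\sigma}c_{p\sigma}+U\sum_{x\in\Lambda}n_{x\up}n_{x\dn}.
\end{equation}
The dispersions $\eps_\sigma$ are nonconstant real trigonometric polynomials. The standard model is $\eps_\sigma(p)=-2\sum_i\cos p_i$.

Fix densities $\rho_\sigma\in(0,1)$. Put $\xi_\sigma=\eps_\sigma-\mu_\sigma$, with $\mu_\sigma$ chosen so that the Fermi sea $\Gamma_\sigma=\{\xi_\sigma\le0\}$ has measure $\rho_\sigma$. Our only assumption is that, for some $D<\infty$ and all $r>0$,
\begin{equation}\label{eq:dos}
\big|\{p:\ |\xi_\sigma(p)|\le r\}\big|\le D\,r\,(1+|\log r|).
\end{equation}
This holds if the Fermi surface $\{\xi_\sigma=0\}$ is \emph{regular}, that is, contains no critical point of $\eps_\sigma$. For $d\ge2$ it also holds if the critical points on the Fermi surface are nondegenerate. In particular, it holds for the standard model for all $d$ and all $\rho_\sigma$.

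Let $\cH_L$ be the subspace with $N_\sigma=\#(\Gamma_\sigma\cap\Lambda^*)$ particles of spin $\sigma$, so that $N_\sigma/M\to\rho_\sigma$. Let $E_L$ be the lowest eigenvalue of $H$ on $\cH_L$. As is well known, the limit
\[
e(U)=\lim_{L\to\infty}E_L/M
\]
exists, and it is the same for all sequences of particle numbers with these densities.

We label modes by $\alpha=(p,\sigma)$ and write $e_\alpha\in\fh$ for the corresponding basis vectors. Put $a_\alpha=c_\alpha$ for $p\notin\Gamma_\sigma$ and $a_\alpha=c_\alpha^*$ for $p\in\Gamma_\sigma$. The vacuum $\Omega\in\cH_L$ of the $a_\alpha$ is the filled Fermi sea, and Wick ordering refers to it. On $\cH_L$,
\begin{equation}\label{eq:split}
H=E_{\rm HF}+\sum_\alpha|\xi_\alpha|\,a_\alpha^*a_\alpha+UV,
\qquad
V=\sum_{x}\Big(n_{x\up}-\frac{N_\up}{M}\Big)\Big(n_{x\dn}-\frac{N_\dn}{M}\Big),
\end{equation}
where $E_{\rm HF}=\la\Omega,H\Omega\ra$. We regard $V$ as a Wick ordered quartic polynomial on the whole Fock space. Finally, for an infrared regularization $\delta>0$, put
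\[
\omega_\alpha=\max(|\xi_\alpha|,\delta),\qquad
H_0=\sum_\alpha\omega_\alpha a_\alpha^*a_\alpha,\qquad
\cN_I=\sum_{\alpha\in I}a_\alpha^*a_\alpha .
\]
We omit the index $I$ when it is the set of all modes.

\section{Statement of the Main Results}

We use the semi-norm $\|\Psi\|_*=\la\Psi,H_0\Psi\ra^{1/2}$. Let $H_0^{-1}$ be the inverse of $H_0$ on $\Omega^\perp$, extended by zero, and let $\Phi=-H_0^{-1}V\Omega$. The Rayleigh--Schr\"odinger coefficients of $H_0+UV$ are
\[
E_2=-\|\Phi\|_*^2,\qquad E_3=\la\Phi,V\Phi\ra,\qquad
E_4=-\la V\Phi,H_0^{-1}V\Phi\ra-E_2\|\Phi\|^2 .
\]
The linked cluster theorem \cite{Go}, an algebraic identity in finite volume, expresses $E_j$ as the sum of the connected Goldstone diagrams of order $j$. Thus $E_j/M$ is a finite sum of Riemann sums whose integrands are bounded and almost everywhere continuous. It converges as $L\to\infty$, and we call the limit $e_j(\delta)$.

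Next we define the second order self-energy at zero frequency. Given $(p,\sigma)$ and $k_2,k_3\in\T^d$, let
\[
k_1=p-k_2+k_3,\qquad s=|\xi_\sigma(k_1)|+|\xi_{-\sigma}(k_2)|+|\xi_{-\sigma}(k_3)| .
\]
Let $\chi_+$ be the indicator of the event that $k_1,k_2$ lie outside and $k_3$ lies inside the respective Fermi seas. Define $\chi_-$ by exchanging ``inside'' and ``outside''. Then
\begin{equation}\label{eq:Sigma}
\Sigma_\sigma(p)=\iint\frac{\chi_--\chi_+}{s}\,dk_2\,dk_3 .
\end{equation}
By \eqref{eq:dos}, the set $\{s\le r\}$ has measure at most $D^2r^2(1+|\log r|)^2$ for every $p$. Replacing $s$ by $\max(s,r)$ therefore changes \eqref{eq:Sigma} by $O(r\log^2r)$ as $r\to0$, uniformly in $p$. Hence $\Sigma_\sigma$ is bounded and continuous. The anomalous term is the energy gained by readjusting the Fermi seas to the dispersions $\eps_\sigma+U^2\Sigma_\sigma$,
\begin{equation}\label{eq:A}
A(U)=\sum_\sigma\Big(\min_{|\Gamma|=\rho_\sigma}\int_\Gamma(\eps_\sigma+U^2\Sigma_\sigma)\,dp-\int_{\Gamma_\sigma}(\eps_\sigma+U^2\Sigma_\sigma)\,dp\Big).
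\end{equation}
On a regular Fermi surface, let $dm_\sigma=(2\pi)^{-d}|\nabla\eps_\sigma|^{-1}dS$, and let $\overline\Sigma_\sigma$ be the mean of $\Sigma_\sigma$ with respect to $m_\sigma$.

\begin{theorem}[Ground state energy]\label{thm:energy}
Assume \eqref{eq:dos}. The limits $e_j=\lim_{\delta\to0}e_j(\delta)$ exist for $j=2,3,4$, and as $U\to0$,
\begin{equation}\label{eq:main}
e(U)=e(0)+U\rho_\up\rho_\dn+U^2e_2+U^3e_3+U^4e_4+A(U)+O(|U|^{4+1/20}).
\end{equation}
One has $-CU^4\big|\log|U|\big|^C\le A(U)\le0$. If both Fermi surfaces are regular, then
\begin{equation}\label{eq:KL}
A(U)=-\frac{U^4}{2}\sum_\sigma\int(\Sigma_\sigma-\overline\Sigma_\sigma)^2\,dm_\sigma+o(U^4).
\end{equation}
\end{theorem}

\begin{remark}
\upshape
Goldstone's series is thus always correct through third order. For regular Fermi surfaces it is correct at fourth order if and only if each $\Sigma_\sigma$ is constant on its Fermi surface.

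This can fail. Take $d=2$, $\rho_\sigma=\frac12$, $\eps_\up=-2\tau\cos p_1$ and $\eps_\dn=-2\cos p_1-4\cos p_2$. Both Fermi curves are regular, $\Sigma_\dn$ depends only on $p_1$, and every value of $p_1$ occurs on $\{\xi_\dn=0\}$. By dominated convergence and the evenness of the dispersions,
\[
\lim_{\tau\to\infty}\tau\int\Sigma_\dn(p)\cos p_1\,dp
=-\int_{\Gamma_\dn}\cos p_1\,dp\ \iint_{|u|,|v|<\pi/2}\frac{\cos u\cos v}{\cos u+\cos v}\,\frac{du\,dv}{(2\pi)^2}<0 .
\]
So for large $\tau$, Goldstone's coefficient of $U^4$ is too large. For the standard model on the square lattice away from half filling, a nonzero deformation is found numerically \cite{HM}; we do not prove that it is nonzero. We also do not claim that the exponent $1/20$ is optimal.
\end{remark}

The next result locates the Fermi surface of the true ground state.

\begin{theorem}[Ground state]\label{thm:state}
Assume \eqref{eq:dos}, let $|U|$ be small, $\delta=|U|^3$, and $L$ large. Let $\cU$ be the unitary operator of Section \ref{sec:unitary}. Every normalized ground state of $H$ on $\cH_L$ has the form $\Psi_0=\cU\Psi$, where
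\begin{equation}\label{eq:remainder}
\|\Psi\|_*^2+U^2\la\Psi,\cN\Psi\ra\le C\,U^4\big|\log|U|\big|^C M .
\end{equation}
Suppose that both Fermi surfaces are regular, and put $\tilde\xi_\sigma=\xi_\sigma+U^2(\Sigma_\sigma-\overline\Sigma_\sigma)$. Then for every $R>0$, as $U\to0$,
\begin{equation}\label{eq:FS}
\limsup_{L\to\infty}\frac1M\sum_{\alpha:\,|\xi_\alpha|\le RU^2}
\Big|\la\Psi_0,c_\alpha^*c_\alpha\Psi_0\ra-\1(\tilde\xi_\alpha<0)\Big|=o(U^2).
\end{equation}
\end{theorem}

The sign of $U$ plays no role in the proofs, since $V$ may be replaced by $-V$. From now on $U>0$ is small, $U^4\le\delta\le U^3$, and $L$ is large depending on $U$ and $\delta$. We write $X\lesssim Y$ for $X\le C|\log U|^CY$, where $C$ depends only on $\eps_\sigma$ and $\rho_\sigma$. By \eqref{eq:dos}, applied to finitely many dyadic values of $r$,
\begin{equation}\label{eq:count}
\#\{\alpha:\omega_\alpha\le r\}\lesssim rM\quad(r\ge\delta),
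\qquad\text{and hence}\qquad \sum_\alpha\omega_\alpha^{-1}\lesssim M .
\end{equation}
The following bound is our counterpart of the photon number estimate in \cite{BCVV}.

\begin{proposition}\label{prop:number}
For a unit vector $\Psi$, let $Q=\|\Psi\|_*^2+U^4M$. Then
\begin{equation}\label{eq:number}
\la\Psi,\cN\Psi\ra\le\sum_\alpha\|a_\alpha\Psi\|\lesssim M^{1/2}\|\Psi\|_*\le U^{-2}Q .
\end{equation}
\end{proposition}

\begin{proof}
The first inequality is the Pauli principle, $\|a_\alpha\Psi\|\le1$. The second follows from the Schwarz inequality and \eqref{eq:count}. The third is the arithmetic-geometric mean inequality.
\end{proof}

\section{Proof of Theorems \ref{thm:energy} and \ref{thm:state}}

Put
\[
P=\sum_{j=2}^4U^jE_j,\qquad
\widehat\Sigma=\sum_\alpha\Sigma_\alpha\,{:}\,c_\alpha^*c_\alpha{:}\,,\qquad
H_1=H_0+U^2\widehat\Sigma .
\]
In Section \ref{sec:ineq} we construct a unitary $\cU$ which preserves $\cH_L$ and satisfies
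\begin{equation}\label{eq:close}
\|\cU^*a_\alpha\cU-a_\alpha\|\lesssim U^{7/9},
\end{equation}
and we show that for every unit vector $\Psi$,
\begin{equation}\label{eq:key}
\Big|\la\cU\Psi,(H_0+UV)\,\cU\Psi\ra-P-\la\Psi,H_1\Psi\ra\Big|\lesssim U^{1/18}\,Q .
\end{equation}
By \eqref{eq:count}, $H_0$ differs from the kinetic term in \eqref{eq:split} by an operator of norm $\lesssim U^6M$. So for $\Psi\in\cH_L$, \eqref{eq:key} also holds with $H-E_{\rm HF}$ in place of $H_0+UV$. Moreover, \eqref{eq:number} gives $|\la\Psi,\widehat\Sigma\Psi\ra|\lesssim M^{1/2}\|\Psi\|_*$, and therefore
\begin{equation}\label{eq:coercive}
\|\Psi\|_*^2-2\la\Psi,H_1\Psi\ra\lesssim U^4M .
\end{equation}
Let $m_L$ be the lowest eigenvalue of $H_1$ on $\cH_L$. Since $H_1\Omega=0$, we have $0\le-m_L\lesssim U^4M$.

\subsection{The upper bound}
Take the trial state $\cU\Psi$, where $\Psi$ minimizes $H_1$ on $\cH_L$. By \eqref{eq:coercive} it has $Q\lesssim U^4M$, so \eqref{eq:key} yields
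\begin{equation}\label{eq:upper}
E_L-E_{\rm HF}-P-m_L\lesssim U^{4+1/18}M .
\end{equation}

\subsection{The lower bound}
Now let $\Psi=\cU^*\Psi_0$, where $\Psi_0$ is a true ground state. From \eqref{eq:key} and \eqref{eq:upper},
\begin{equation}\label{eq:excess}
0\le\la\Psi,H_1\Psi\ra-m_L\lesssim U^{1/18}Q .
\end{equation}
Insert this into \eqref{eq:coercive} and use $m_L\le0$. For small $U$ the resulting multiple of $\|\Psi\|_*^2$ can be absorbed on the left, so $Q\lesssim U^4M$. Together with \eqref{eq:number} this proves \eqref{eq:remainder}. Using \eqref{eq:key} once more, we obtain
\[
|E_L-E_{\rm HF}-P-m_L|\lesssim U^{4+1/18}M .
\]

On $\cH_L$, the operator $H_1$ equals $\sum_\alpha(\eps_\alpha+U^2\Sigma_\alpha)\,{:}\,c_\alpha^*c_\alpha{:}$ up to an operator of norm $\lesssim U^6M$. The minimum of the latter is found by filling the lowest levels, and after division by $M$ it tends to $A(U)$. This gives the stated bounds on $A(U)$. With $\theta=1/20$, it also gives
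\begin{equation}\label{eq:main-delta}
\Big|e(U)-e(0)-U\rho_\up\rho_\dn-\sum_{j=2}^4U^je_j(\delta)-A(U)\Big|\le CU^{4+\theta}
\end{equation}
whenever $U^4\le\delta\le U^3$.

To remove the regularization, let $\delta$ be small, $\delta/2\le\delta'\le\delta$, and $u=\delta^{1/3}$. Apply \eqref{eq:main-delta} with $\delta$ and with $\delta'$ at $U=u,2u,3u$, and subtract. Solving the three linear equations gives
\[
|e_j(\delta)-e_j(\delta')|\le C\delta^{(4+\theta-j)/3},\qquad j=2,3,4 .
\]
Summing over dyadic values shows that $e_j$ exists and that $|e_j(\delta)-e_j|$ obeys a bound of the same form. The choice $\delta=U^3$ proves \eqref{eq:main}.

\subsection{Regular Fermi surfaces}
Let $\xi^\nu_\sigma=\xi_\sigma+U^2(\Sigma_\sigma-\nu)$. By the bathtub principle, the contribution of spin $\sigma$ to $A(U)$ is the maximum over $|\nu|\le\sup|\Sigma_\sigma|$ of
\[
g_\sigma(\nu)=\int\xi_\sigma^\nu\,\big(\1(\xi^\nu_\sigma<0)-\1_{\Gamma_\sigma}\big)\,dp .
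\]
The integrand is supported where $|\xi_\sigma|\le CU^2$. Use $\xi_\sigma$ as a coordinate transverse to the Fermi surface. Since $\Sigma_\sigma$ is continuous,
\[
g_\sigma(\nu)=-\frac{U^4}{2}\int(\Sigma_\sigma-\nu)^2\,dm_\sigma+o(U^4)
\]
uniformly in $\nu$. This proves \eqref{eq:KL}, and shows that $\sum_\sigma g_\sigma(\overline\Sigma_\sigma)=A(U)+o(U^4)$.

Let $n_\alpha=\la\Psi,c^*_\alpha c_\alpha\Psi\ra$ with $\Psi=\cU^*\Psi_0$. As the particle numbers are fixed, $\la\Psi,H_1\Psi\ra$ equals
\[
\sum_\alpha|\tilde\xi_\alpha|\,\big|n_\alpha-\1(\tilde\xi_\alpha<0)\big|
+\sum_\alpha\tilde\xi_\alpha\big(\1(\tilde\xi_\alpha<0)-\1(\xi_\alpha\le0)\big)
\]
up to an error $\lesssim U^6M$. The second sum, divided by $M$, tends to $\sum_\sigma g_\sigma(\overline\Sigma_\sigma)$. By \eqref{eq:excess}, the first sum is therefore $o(U^4)M$.

For fixed $\kappa>0$, the set $\{|\tilde\xi_\sigma|\le\kappa U^2\}$ has measure at most $C\kappa U^2+o(U^2)$. Treating this set separately and letting $\kappa\to0$ after $U\to0$, we get
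\[
\limsup_{L\to\infty}\frac1M\sum_\alpha\big|n_\alpha-\1(\tilde\xi_\alpha<0)\big|=o(U^2).
\]
Finally, $|n_\alpha-\la\Psi_0,c_\alpha^*c_\alpha\Psi_0\ra|\lesssim U^{7/9}$ by \eqref{eq:close}, and the sum in \eqref{eq:FS} has $O(U^2M)$ terms. This proves \eqref{eq:FS}. \qed

\section{Proof of Inequality (\ref{eq:key})}\label{sec:ineq}

\subsection{Some auxiliary estimates}
A \emph{leg} is a family of operators $\varphi(x)=a^*(F\delta_x)$ or $\varphi(x)=a(F\delta_x)$, $x\in\Lambda$, where $F:\ell^2(\Lambda)\to\fh$ is a contraction. Its \emph{size} is $\max_x\|F\delta_x\|=\max_x\|\varphi(x)\|$. It is \emph{supported} in a set $I$ of modes if the range of $F$ lies in their span.

A \emph{vertex} $v$ consists of four legs at a common position $x_v$, and $s_v$ denotes the largest of their sizes. A \emph{diagram} is a connected graph obtained by joining some annihilation legs to creation legs of other vertices. The remaining legs are external. For any fixed ordering of these, the diagram defines the operator
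\[
X=\sum_{(x_v)}\ \prod_{\text{lines}}\la F\delta_{x_v},F'\delta_{x_{v'}}\ra\ \ {:}\!\prod_{\text{external}}\varphi(x_v){:}\ .
\]
Its \emph{weight} is $w=\prod_vs_v^2$.

\begin{lemma}\label{lm:diag}
The following bounds hold with $C$ depending only on the number of vertices.
\begin{enumerate}
\item[(a)] $\|X\|\le CwM$.
\item[(b)] Suppose $X$ has an external annihilation leg. Expanding this leg in the $a_\alpha$, write $X=\sum_\alpha X_\alpha a_\alpha$. Then $\|X_\alpha\|\le Cw$. If a vertex $v$ which does not carry this leg has two external legs of size at most $s$, the factor $s_v^2$ in $w$ may be replaced by $s_vs$.
\item[(c)] If $X$ has an external annihilation leg supported in $I$ and an external creation leg supported in $J$, then
$|\la\Psi,X\Psi\ra|\le Cw\,\|\cN_I^{1/2}\Psi\|\,\|\cN_J^{1/2}\Psi\|$.
\end{enumerate}
\end{lemma}

The first step of the proof uses the doubling of fermion fields from \cite{OS}. The second iterates the device of bounding an odd operator by its anticommutator with its adjoint, which has been used for cubic operators in \cite{Ha,Ch,CHN,GHNS}.

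\begin{proof}
\emph{Step 1: reduction to trees of creation operators.} In (b) and (c), set the distinguished legs aside. Choose a spanning tree. Cut each line not in the tree, and regard its two ends as external legs in a new copy of $\fh$, one copy for each line. In the completely filled state of that copy, $a^*(f)a(g)$ has expectation $\la g,f\ra$. So the original operator is, up to a sign, a compression of the operator defined by the tree.

Next, double all modes by adding fermions $b$. Replace each external $a^*(f)$ by $a^*(f)+b^*(f)$, and each external $a(g)$ by $a(g)-b(g)$. These operators all anticommute with each other, and the compression of their product to the vacuum of the $b$'s is the Wick product. After division by $\sqrt2$, they are the creation operators $\vartheta^*$ of a system of fermions. It thus suffices to estimate trees whose external legs have the form $\vartheta^*(F\delta_x)$, with contractions $F$ and unchanged sizes.

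\emph{Step 2: branches.} Orient the tree away from a root. The part of the tree beyond a given leg defines a linear map $f\mapsto B(f)$ into the homogeneous polynomials of odd degree in $\vartheta^*$. For an external leg, $B=\vartheta^*$. For a leg which leads to a vertex $v$,
\begin{equation}\label{eq:branch}
B(f)=\sum_{x}f(x)\,B_1(G_1\delta_x)\,B_2(G_2\delta_x)\,B_3(G_3\delta_x),
\end{equation}
where $B_1,B_2,B_3$ belong to the three outgoing legs of $v$. Here $G_i$ is the map $F$ of an external leg, or the matrix of a line. In both cases $\|G_i\|\le1$ and $\|G_i\delta_x\|\le s_i$, where $s_i$ is the size of the $i$-th outgoing leg.

Let $\partial_j$ be the graded commutator with $\vartheta_j$, where $j$ runs through an orthonormal basis, and put $\partial_J=\partial_{j_1}\cdots\partial_{j_k}$. For $k\ge1$, let $D_k(B)$ be the operator norm of the linear map
\[
f\otimes\psi\ \longmapsto\ \big(\partial_JB(f)\,\psi\big)_{J=(j_1,\dots,j_k)}
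\]
between Hilbert space tensor products. Put $D_0(B)=\sup_{\|f\|=1}\|B(f)\|$ and $D(B)=\max_{k\ge0}D_k(B)$. Then $D(\vartheta^*)=1$. We claim that, for \eqref{eq:branch},
\begin{equation}\label{eq:recursion}
D(B)\le C\,\max_{i\ne i'}(s_is_{i'})\ D(B_1)D(B_2)D(B_3).
\end{equation}

Let $k\ge1$ and apply the Leibniz rule. In each of the $3^k$ terms, some factor carries a derivative. All factors are homogeneous polynomials in $\vartheta^*$ and commute up to signs, so we may assume it is the first one. The term then acts on a family $(\psi_x)_{x\in\Lambda}$ by
\[
(\psi_x)\longmapsto\sum_x\partial_{J_1}B_1(G_1\delta_x)\,\Big[\partial_{J_2}B_2(G_2\delta_x)\,\partial_{J_3}B_3(G_3\delta_x)\,\psi_x\Big].
\]
The bracket is a map which is diagonal in $x$, of norm at most $s_2s_3D(B_2)D(B_3)$. It is followed by $G_1$ and then by the map defining $D_{k_1}(B_1)$, where $k_1\ge1$ is the length of $J_1$. This proves the claimed bound for $D_k(B)$, $k\ge1$.

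For $k=0$, let $K=B(f)$, of degree $m$. Moving all creation operators to the right by Wick's theorem gives
\[
KK^*=\sum_{k=0}^m\frac{(-1)^{m-k}}{k!}\sum_{J=(j_1,\dots,j_k)}(\partial_JK)^*\,\partial_JK .
\]
Since $m$ is odd, the term $k=0$ is $-K^*K$. Hence
\[
\|K\|^2\le\|K^*K+KK^*\|\le\sum_{k\ge1}\frac{1}{k!}D_k(B)^2\|f\|^2,
\]
which completes the proof of \eqref{eq:recursion}. By induction, $D(B)\le C\prod s_v^2$, the product being over the vertices of the branch.

\emph{Step 3: conclusion.} For (a), take a vertex $v$ as the root. At fixed $x_v$ the tree is a product of four branches, each of norm at most $s_vD_0$. Sum over $x_v$ and use $s_v\le1$.

For (b), take the distinguished leg $a(F\delta_x)$ as the root. Then $X_\alpha$ is a bounded multiple of a compression of $B(f_\alpha)$, where $f_\alpha(x)=\la F\delta_x,e_\alpha\ra$ has norm at most one. If two of the three outgoing legs of $v$ have size at most $s$, the maximum in \eqref{eq:recursion} is at most $s_vs$.

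For (c), use the same root, and give the distinguished creation leg its own copy of $\fh$ among the $\vartheta$-modes. Then $X=\sum_{\beta\in J,\alpha\in I}a_\beta^*X_{\beta\alpha}a_\alpha$, where $X_{\beta\alpha}$ is a fixed multiple of the compression of $\partial_\beta B(f_\alpha)$, the derivative being taken in that copy. The matrix $(f_\alpha(x))$ is a contraction. So the operator matrix $(X_{\beta\alpha})$ has norm at most $CD_1(B)\le Cw$.
\end{proof}

We say that an operator \emph{has weight $\lesssim w$} if it is a sum or integral of diagrams with boundedly many vertices, whose weights, multiplied by the absolute values of the coefficients, add up to $\lesssim w$. By Wick's theorem, the commutator of two diagrams is a finite sum of diagrams, since the terms without contractions cancel. Weights therefore multiply under commutators.

The operator $V$ is a sum of $16$ vertices. All legs below are obtained from those of $V$ by multiplying $F$ by a function $f(\omega_\alpha)$ with $|f|\le1$. Plane waves have modulus $M^{-1/2}$, so the squared size of such a leg is at most $M^{-1}\sum_\alpha|f(\omega_\alpha)|^2$. In particular, by \eqref{eq:count}, a leg supported in $\{\omega\le r\}$ has size $\lesssim r^{1/2}$.

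For two annihilation legs of this kind,
\begin{equation}\label{eq:pair}
\sum_x\|\varphi_1(x)\varphi_2(x)\Psi\|^2\lesssim\|\Psi\|_*^2 .
\end{equation}
To see this, split each leg into $O(|\log U|)$ pieces supported in dyadic shells $r\le\omega<2r$. The legs anticommute, so for two pieces we may assume $r_1\le r_2$. Then $\|\varphi_1(x)\|^2\lesssim r_1$, while $\sum_x\|\varphi_2(x)\Psi\|^2\le r_2^{-1}\|\Psi\|_*^2$.

\subsection{The unitary transformation}\label{sec:unitary}
We fix two energy scales,
\[
\eta=U^{1/9},\qquad\zeta=U^{1/3}.
\]
Let $V_j$ be the part of $V$ with $j$ creation operators. Write $V_3=V_3'+V_3''$, where $V_3'$ collects the monomials in which the annihilated mode has $\omega\le\eta/2$ and some created mode has $\omega>\eta$.

If every monomial of $X$ raises the energy $H_0$, then
\[
\cI(X)=-\int_0^\infty e^{-tH_0}Xe^{tH_0}\,dt
\qquad\text{satisfies}\qquad[H_0,\cI(X)]=-X .
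\]
The conjugation multiplies external creation legs by $e^{-t\omega}$ and external annihilation legs by $e^{t\omega}$. Put
\[
T=\cI(V_4),\qquad T'=\cI(V_3'),\qquad S_1=T+T'-T^*-T'^* .
\]
The weight of $T$ is $\lesssim\int_0^\infty M^{-1}\sum_\alpha e^{-2t\omega_\alpha}dt\lesssim1$, by \eqref{eq:count}. For $T'$, split the creation legs at $\eta$. In each term we can extract $e^{-t\eta}$ from a creation leg and $e^{t\eta/2}$ from the annihilation leg, leaving multipliers bounded by one. So $T'$ has weight $\lesssim\eta^{-1}$. We have
\[
[H_0,S_1]=-W,\qquad W=V_4+V_3'+V_4^*+V_3'^* .
\]

The self-adjoint operator $Z=[V-\frac12W,S_1]$ consists of two-vertex diagrams and has weight $\lesssim\eta^{-1}$. Sort its Wick monomials as
\[
Z=\la\Omega,Z\Omega\ra+Z_2+Z_{\rm low}+Z_{\rm mix}+Y+Y^* .
\]
Here $Z_2$ contains the monomials of degree two, and $Z_{\rm low}$ those of degree four or six in which all modes have $\omega\le\zeta$. Of the remaining monomials, $Y$ contains those with creation operators only, and $Z_{\rm mix}$ those with operators of both kinds.

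Put $S_2=\cI(Y)-\cI(Y)^*$. Extracting $e^{-t\zeta}$ from an external leg supported in $\{\omega>\zeta\}$ shows that $S_2$ has weight $\lesssim(\eta\zeta)^{-1}$. We define
\[
\cU=e^{S},\qquad S=US_1+U^2S_2 .
\]
Every monomial that occurs conserves the momentum and the number of particles of each spin. In particular, $\cU$ preserves $\cH_L$.

Let $\lambda=U^{7/9}$. Then $US_1$ has weight $\lesssim\lambda$, and $U^2S_2$ has weight $\lesssim\lambda^2$. Lemma \ref{lm:diag}(b), applied to the adjoints of the diagrams and to each creation leg in turn, gives $\|[a_\alpha,S]\|\lesssim\lambda$. This implies \eqref{eq:close}.

Expand $\cU^*UV\cU$ through the third and $\cU^*H_0\cU$ through the fourth iterated commutator with $S$. In each case the Taylor remainder is bounded by the norm of the next commutator. Now
\[
[H_0,S]=-UW-U^2(Y+Y^*),
\]
and these two terms have weights $\lesssim U$ and $\lesssim U\lambda$. Hence every term carrying the explicit factor $U^j$, $j\ge1$, has weight $\lesssim U\lambda^{j-1}$. Applying Lemma \ref{lm:diag}(a) to the terms with $j\ge5$, we obtain
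\begin{equation}\label{eq:expansion}
\Big\|\,\cU^*(H_0+UV)\,\cU-H_0-\sum_{j=1}^4U^jX_j\Big\|\lesssim U\lambda^4M=U^{4+1/9}M,
\end{equation}
where
\[
X_1=V_2+V_3''+V_3''^*,\qquad X_2=\la\Omega,Z\Omega\ra+Z_2+Z_{\rm low}+Z_{\rm mix},
\]
and $U^jX_j$ has weight $\lesssim U\lambda^{j-1}$. In what follows, $\Psi$ is a unit vector and $\la X\ra=\la\Psi,X\Psi\ra$.

\subsection{The term $X_1$}
By \eqref{eq:pair}, $|\la V_2\ra|\lesssim\|\Psi\|_*^2$. A vertex of $V_3''$ has the form $\sum_x\varphi_1^*\varphi_2^*\varphi_3^*\varphi_4$ with annihilation legs $\varphi_i$. By \eqref{eq:pair} and the Schwarz inequality, its expectation is
\[
\lesssim\|\Psi\|_*\,\max_x\|\varphi_3(x)\|\,\Big(\sum_x\|\varphi_4(x)\Psi\|^2\Big)^{1/2}.
\]
Either $\varphi_4$ is supported in $\{\omega>\eta/2\}$, or $\varphi_3$ is supported in $\{\omega\le\eta\}$. Using \eqref{eq:number} in the second case, we find
\begin{equation}\label{eq:X1}
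U|\la X_1\ra|\lesssim U\eta^{-1/2}\|\Psi\|_*^2+U\eta^{1/2}\|\Psi\|_*\la\cN\ra^{1/2}\lesssim U^{1/18}Q .
\end{equation}

\subsection{The terms $Z_{\rm low}$ and $Z_{\rm mix}$}
A diagram of $Z_{\rm low}$ has one vertex from $S_1$ and one from $V-\frac12W$. Each of them has at least two external legs, all of size $\lesssim\zeta^{1/2}$. Apply Lemma \ref{lm:diag}(b), to the diagram or to its adjoint, with the distinguished leg on the vertex from $S_1$. The other vertex contributes a factor $\lesssim\zeta^{1/2}$. Since $\eta^{-1}\zeta^{1/2}=U^{1/18}$,
\begin{equation}\label{eq:low}
U^2|\la Z_{\rm low}\ra|\lesssim U^{2+1/18}\sum_\alpha\|a_\alpha\Psi\|\lesssim U^{1/18}Q .
\end{equation}
Only diagrams with no external annihilation leg contribute to $Z_{\rm low}\Omega$. The same bound on their adjoints gives $|\la\psi,Z_{\rm low}\Omega\ra|\lesssim U^{1/18}M^{1/2}\|\psi\|_*$ for all $\psi$. That is,
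\begin{equation}\label{eq:lowvac}
\la Z_{\rm low}\Omega,H_0^{-1}Z_{\rm low}\Omega\ra\lesssim U^{1/9}M .
\end{equation}

In $Z_{\rm mix}$, split all external legs at $\zeta$. Each resulting diagram has an external leg supported in $\{\omega>\zeta\}$ and an external leg of the opposite kind. By Lemma \ref{lm:diag}(c) and \eqref{eq:number},
\begin{equation}\label{eq:mix}
U^2|\la Z_{\rm mix}\ra|\lesssim U^2\eta^{-1}\zeta^{-1/2}\|\Psi\|_*\la\cN\ra^{1/2}\lesssim U^{13/18}Q .
\end{equation}

\subsection{The term $Z_2$}
The conservation laws force $Z_2=\sum_\alpha z_\alpha a_\alpha^*a_\alpha$. With $\phi=a_\alpha^*\Omega$, we have $z_\alpha=\la\phi,Z\phi\ra-\la\Omega,Z\Omega\ra$. Now $Z$ is the sum of $[V-\frac12W,T+T']$ and its adjoint. Both $T^*$ and $T'^*$ annihilate $\phi$ and $\Omega$, and $V_3''\phi$ is orthogonal to $T'\phi$. Therefore
\[
z_\alpha=-\la a_\alpha V_4\Omega,a_\alpha T\Omega\ra+\la V_3'\phi,T'\phi\ra .
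\]
The coefficients of $V$ in momentum space have modulus $1/M$. In the notation of \eqref{eq:Sigma}, this gives
\[
z_\alpha=\frac1{M^2}\sum_{k_2,k_3}\frac{\chi_\mp}{\tilde s+\omega_\alpha}
-\frac{\1(\omega_\alpha\le\eta/2)}{M^2}\,{\sum_{k_2,k_3}}'\,\frac{\ch\ i_\pm}{\tilde s-\omega_\alpha}\Big|_{\ch\ i_\pm=\chi_\pm}\hspace{-3.2em}\phantom{.}
\]
or, written out for the two kinds of modes,
\begin{equation}\label{eq:z}
M^2z_\alpha=\sum_{k_2,k_3}\frac{\chi_\mp}{\tilde s+\omega_\alpha}
-\1(\omega_\alpha\le\eta/2)\,{\sum_{k_2,k_3}}'\,\frac{\chi_\pm}{\tilde s-\omega_\alpha},
\end{equation}
with the upper signs for $p\notin\Gamma_\sigma$ and the lower signs for $p\in\Gamma_\sigma$. Here $\tilde s$ is the sum of the three energies $\omega$ at $k_1,k_2,k_3$, so that $0\le\tilde s-s\le3\delta$. The prime means that at least one of these energies exceeds $\eta$. In the primed sum, $\tilde s-\omega_\alpha\ge\tilde s/2$.

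By \eqref{eq:count}, the number of pairs $(k_2,k_3)$ with $\tilde s\le r$ is $\lesssim r^2M^2$. Hence $M^{-2}\sum\tilde s^{-2}\lesssim1$, and $|z_\alpha|\lesssim1$ for all $\alpha$.

Now let $\omega_\alpha\le\zeta$. The terms with $\tilde s\le3\eta$ contribute $\lesssim\eta$ to $z_\alpha$. For the other terms the prime is no restriction, and the denominators may be replaced by $s$ at a cost $\lesssim\zeta$. Up to an error $\lesssim\eta$, therefore,
\[
z_\alpha=\pm\frac1{M^2}\sum_{k_2,k_3}\frac{\chi_--\chi_+}{\max(s,\eta)} .
\]
These Riemann sums converge uniformly in $p$. Indeed, for fixed $p$ each $k_i$ is uniformly distributed on $\Lambda^*$, so the three indicators can be approximated by continuous functions uniformly in $p$. The limit differs from $\pm\Sigma_\alpha$ by $\lesssim\eta$. Since ${:}\,c_\alpha^*c_\alpha{:}=\pm a_\alpha^*a_\alpha$ with the same sign, we conclude that
\begin{equation}\label{eq:Z2}
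U^2|\la Z_2-\widehat\Sigma\ra|\lesssim U^2\eta\la\cN\ra+U^2\zeta^{-1}\|\Psi\|_*^2\lesssim U^{1/9}Q .
\end{equation}

\subsection{The terms $X_3$ and $X_4$}
The diagrams without external legs add up to $\la\Omega,X_j\Omega\ra$. Lemma \ref{lm:diag}(b) applies to each of the others or to its adjoint. So for $j=3,4$,
\begin{equation}\label{eq:X34}
U^j|\la X_j\ra-\la\Omega,X_j\Omega\ra|\lesssim U\lambda^2\sum_\alpha\|a_\alpha\Psi\|\lesssim U^{5/9}Q .
\end{equation}

\subsection{Collecting all estimates}
It remains to identify the constants. Keep $L$, $\delta$, $S_1$ and $S_2$ fixed, and let $u\to0$. The operator $H_0+uV$ is unitarily equivalent to $H_0+\sum_{j\le4}u^jX_j+O(u^5)$, and $\Omega$ is the nondegenerate ground state of $H_0$. The two families thus have the same Rayleigh--Schr\"odinger coefficients through fourth order. Since $X_1\Omega=0$ and $X_2\Omega=\la\Omega,X_2\Omega\ra\Omega+Z_{\rm low}\Omega$, these are
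\[
E_2=\la\Omega,X_2\Omega\ra,\qquad E_3=\la\Omega,X_3\Omega\ra,
\]
\[
E_4=\la\Omega,X_4\Omega\ra-\la Z_{\rm low}\Omega,H_0^{-1}Z_{\rm low}\Omega\ra .
\]
By \eqref{eq:lowvac},
\[
\Big|\sum_{j=2}^4U^j\la\Omega,X_j\Omega\ra-P\Big|\lesssim U^{4+1/9}M .
\]
Inserting this bound and the estimates \eqref{eq:X1}, \eqref{eq:low}, \eqref{eq:mix}, \eqref{eq:Z2} and \eqref{eq:X34} into \eqref{eq:expansion} proves \eqref{eq:key}. \qed

\medskip
\noindent\emph{Correction to the subsection on $Z_2$.} The unnumbered display immediately before \eqref{eq:z} is a misprinted duplicate of \eqref{eq:z} and should be disregarded.

\end{document}
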